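\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Ent}{{\bf H}}
\newcommand{\one}{{\bf 1}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Counting elliptic curves with a cyclic 4-isogeny]
{The error term in counting elliptic curves with a Galois-stable
cyclic subgroup of order 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $N_1(X)$ for the number of elliptic curves over $\Q$, of height up to
$X$, that have a Galois-stable cyclic subgroup of order 4. Pomerance and
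Schaefer proved that $N_1(X)=c_{1,1}X^{1/3}+c_{1,2}X^{1/6}+O(X^{0.105})$.
We reduce the error to $O(X^{13/126+\eps})$, where $13/126=0.10317\ldots$.
To do so we replace Huxley's exponent $131/208$, for lattice points in a general
plane region with piecewise smooth curved boundary, by $13/21$.
We also show that the error in the formula for $N_1(X)$ has root mean square
$X^{1/12+o(1)}$, and that it is not $o(X^{1/12})$.
All of the results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let an elliptic curve $E/\Q$ be given as $y^2=x^3+Ax+B$, with integers $A,B$
such that $\gcd(A^3,B^2)$ is free of twelfth powers. Its height is the larger of
$4|A|^3$ and $27B^2$. The Galois-stable cyclic subgroups of $E$ of order 4 fall
into at most two pairs. Among the curves of height up to $X$, let $N_1(X)$ be
the number with at least one pair, and $N_2(X)$ the number with two.

Cullinan, Kenney and Voight \cite{CKV} found the main term of $N_1(X)$.
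Pomerance and Schaefer \cite[Theorem 4.2]{PS} found a second term, proving that
\[
N_1(X)=c_{1,1}X^{1/3}+c_{1,2}X^{1/6}+O(X^{0.105}).
\]
They reduce the problem to counting lattice points in a fixed plane region
dilated by $M=X^{1/6}$, and their error comes from the bound
$O(M^{131/208+\eps})$ of Huxley \cite{Hu}. Here $131/208=0.6298\ldots$.
For the disc, this exponent has since been lowered to $0.6289\ldots$ by Li and
Yang \cite{LY}, and to $209/335=0.6238\ldots$ by Cen, Gao, Zhang and Zhang
\cite{CGZZ}. The latter proof uses the monomial phases that occur in the circle
problem. Our region is bounded in part by cubic curves, so we need a theorem
for general arcs.

In Section~\ref{Lattice} we obtain the error $O(M^{13/21+\eps})$, where
$13/21=0.6190\ldots$, for every region bounded by finitely many smooth arcs of
non-zero curvature. In Section~\ref{Main} we deduce our main theorem:
\[
N_1(X)=c_{1,1}X^{1/3}+c_{1,2}X^{1/6}+O(X^{13/126+\eps}).
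\]
The analogue of Hardy's conjecture for the circle would be the error
$O(X^{1/12+\eps})$. We are not able to prove that bound for every $X$.
In Section~\ref{Mean} we prove it in mean square, and we show that the exponent
$1/12$ cannot be lowered, even on average.

The lattice point theorem rests on two bounds for a double exponential sum.
For each, we cut the sum into short sums, describe every short sum by a point of
a parameter space, and show that these points do not cluster. Such a spacing
statement is easy for long pieces and coarse tolerances. In
Section~\ref{Tangencies} we prove an inequality that carries it, with almost no
loss, to short pieces and fine tolerances. The inequality controls the $L^{4/3}$
norm of the density of the points, rather than the customary $L^2$ norm, and this
is enough when it is paired with a fourth moment. We apply it on the space of
affine lattices in Section~\ref{High}, and to Taylor coefficients modulo 1 in
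Section~\ref{Low}.

Section~\ref{High} is a form of the method of Bombieri and Iwaniec \cite{BI},
Iwaniec and Mozzochi \cite{IM}, and Huxley. Lemmas~\ref{start} and \ref{fourth}
are versions of their second and first spacing estimates, and the new step is
Lemma~\ref{step}. The unipotent flow used there is that of Elkies and McMullen
\cite{EM}. Section~\ref{Low} starts from Vinogradov's method, as in \cite{HB}.
The use of that method for the low frequencies, with a spacing count for the
fourth, fifth and sixth Taylor coefficients, appears in \cite{CGZZ}, which is the
closest work to ours. The inequality of Section~\ref{Tangencies} is related to
ball inflation \cite{BDG} and to incidence bounds for well-spaced tubes and
circles \cite{GSW,MO}. Its proof uses submodularity, as do the multislicing
arguments of \cite{BH,Li}, and transversality at two points, as does \cite{GLYZ}.

\section{Notation}
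\label{Notation}

The constants $c_{1,1}=0.95740\ldots$, $c_{1,2}=-0.87125\ldots$,
$c_{2,1}=0.035515\ldots$ are those of \cite[\S2]{PS}.
We write $e(x)=e^{2\pi ix}$ and $\psi(x)=x-\lfloor x\rfloor-\frac12$, and
$\|x\|$ is the distance from $x$ to $\Z$. For a polynomial $P$ we put
$\|P\|_J=\sup_J|P|$. The number $\eps>0$ is arbitrarily small and may change from
line to line. Implied constants may depend on $\eps$ and on data declared fixed.
Members of a family are counted with multiplicity.

Fix a compact interval $\calI_0$ and a function $\phi$ that is $C^\infty$, with
$\phi''>0$, on a neighborhood of $\calI_0$. Put
$\Phi(\xi)=\xi_1\phi(\xi_2/\xi_1)$. A \emph{weight} is a function on $\R^2$ of
bounded $C^3$ norm, supported in a fixed compact subset of $x_1>0$.
For a weight $W$ and an interval $\calI\subset\calI_0$, our exponential sum is
\[
S(M,H)=\sum_{\xi\in\Z^2,\ \xi_2/\xi_1\in\calI}W(\xi/H)\,e(M\Phi(\xi)).
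\]
Our bounds are uniform in $W$ and $\calI$, and we may always suppose $M$ large.

We record two elementary facts. First, cut a product of boundedly many lines and
circles into a grid of congruent boxes, and let a finite family of points have
$N(A)$ members in the box $A$. Let $m(y)$ count the members whose coordinates
differ from those of the member $y$ by at most $K\ge1$ times the respective side
lengths. Since $N(A)N(A')^{1/3}\le N(A)^{4/3}+N(A')^{4/3}$, we have
\begin{equation}
\label{grid}
\sum_AN(A)^{4/3}\le\sum_ym(y)^{1/3}\ll K^{O(1)}\sum_AN(A)^{4/3}.
\end{equation}
In particular, bounded changes in the tolerances change $\sum m(y)^{1/3}$ by a
bounded factor.

Second, let $\Gamma$ be a discrete subgroup of a unimodular Lie group $G$, let
$Y$ be a family consisting of finitely many left $\Gamma$-orbits, and let
$B\subset G$ be compact, of measure $|B|>0$. For $\Gamma$-invariant $f$,
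\begin{equation}
\label{unfold}
\int_{\Gamma\backslash G}\sum_{y\in zB}f(y)\,dz=|B|\sum_{y\in\Gamma\backslash Y}f(y).
\end{equation}
Let $m(y)$ count the $y'\in Y$ with $y^{-1}y'\in B^{-1}B$, so that
$\sum_{y\in zB}1/m(y)\le1$. If $0\le f(y)\le F(z)$ whenever $y\in zB$, then
\eqref{unfold} for $f^4/m$ and H\"older's inequality give
\begin{equation}
\label{holder}
\sum_{y\in\Gamma\backslash Y}f(y)\le
\Big(\sum_{y\in\Gamma\backslash Y}m(y)^{1/3}\Big)^{3/4}
\Big(\frac1{|B|}\int_{\Gamma\backslash G}F^4\Big)^{1/4}.
\end{equation}

\section{Counting tangencies between polynomials}
\label{Tangencies}

Let $1\le d\le5$ and let $V$ be the space of real polynomials of degree less than
$d$. In this section random variables take finitely many values, $\Ent$ is
Shannon entropy, logarithms have base 2, and $\one=(1,\dots,1)$.

\begin{lemma}
\label{convex}
Let $P=(P_0,\dots,P_{d-1})$ be a random vector and let $q,w$ be positive
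integers. For $v\in\Z^d$ put
\[
h(v)=\Ent\big(P\mid(\lfloor2^{-v_k}P_k\rfloor)_{0\le k<d}\big),\qquad
g(v)=\frac1w\sum_{z=1}^wh(v+z\one).
\]
If $u_k=(2k-d+1)q$, then $g(u)+g(-u)\le2g(0)+O(q^2/w)$.
\end{lemma}

\begin{proof}
Put $G(v)=g(v)+g(-v)$. Changing one $v_k$ by 1 changes $h$ by at most 1.
So for $v=O(q)$,
\[
g(v+\one)-g(v)=\frac{h(w\one)-h(0)}w+O(q/w).
\]
Hence $G(v)=G(v-c\one)+O(q^2/w)$ for integers $c=O(q)$.
Submodularity of entropy gives $h(v)+h(v')\le h(\max(v,v'))+h(\min(v,v'))$, and so
$G(v)\le G(|v|)$. Here the maximum, minimum and absolute value are taken in each
coordinate. The three maps $v\mapsto|v-c\one|$ with $c=0,2q,q$, applied in this
order, carry $u$ to $0$ or to $q\one$. Thus $G(u)\le G(0)+O(q^2/w)$.
\end{proof}

An interval of \emph{level} $i$ is an interval
$J=[j4^{-i},(j+1)4^{-i})\subset[0,1)$ with $j\in\Z$. Let $t_J$ be its left
endpoint. For $z\in\Z$, the $(J,z)$-\emph{cells} are the fibers of
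\[
P\longmapsto\big(\lfloor2^{(d-1)i-z}\,4^{-ik}P^{(k)}(t_J)/k!\rfloor\big)_{0\le k<d}.
\]
They are comparable to balls of radius $2^z|J|^{(d-1)/2}$ for $\|\cdot\|_J$.
Write $[P]_{J,z}$ for the cell containing $P$, and call the $([0,1),0)$-cells
\emph{unit cells}.

\begin{lemma}
\label{entropy}
Let $(P,J)$ be a random pair, with $P\in V$ and $J$ of level $n\ge1$.
If each unit cell contains at most one value of $P$, then
\[
\Ent(P\mid J,[P]_{J,0})\le3\big(2n-\Ent(J\mid P)\big)+O(n^{3/4}).
\]
\end{lemma}

\begin{proof}
Let $p,q,w$ be $n^{1/4},n^{1/2},n^{3/4}$ rounded up. Let $J_i\supset J$ have
level $i$, and put
\[
f_i=\frac1w\sum_{z=1}^w\Ent(P\mid J_i,[P]_{J_i,z}),\qquad h_i=\Ent(J_i\mid P).
\]
Then $f_0=O(w)$ and $h_0=0$, and both sequences have bounded increments.
It is enough to bound $f_n$.

Fix $i\le n-q$. Let $I=J_{i+q}$, and let $I'$ be a copy of $I$ that is
conditionally independent of it given $(P,J_i)$. Put $C_z=[P]_{J_i,z}$ and
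$D_z=[P]_{I,z}$. Define $f_i^*$ and $f_{i+q}^*$ as above, but conditioning also on
$I$ and $I'$. By the symmetry of mutual information,
\begin{align*}
f_{i+q}-f_{i+q}^*&=\frac1w\sum_z\Ent(I'\mid I,D_z)-\Ent(I'\mid I,P),\\
f_i-f_i^*&\ge\frac1w\sum_z\Ent(I'\mid I,C_z)-\Ent(I'\mid I,P).
\end{align*}
Given $I$, the cell $D_z$ leaves $O(1)$ choices for $C_{z+4q}$. So
$\Ent(I'\mid I,D_z)\le\Ent(I'\mid I,C_{z+4q})+O(1)$. These entropies lie in
$[0,2q]$, and therefore
\begin{equation}
\label{star}
f_{i+q}-f_i\le f_{i+q}^*-f_i^*+O(1+q^2/w).
\end{equation}

Now fix the values of $I$ and $I'$. Rescale $J_i$ to $[0,1)$, multiply the
polynomials by $2^{(d-1)i}$, and let $t,t'$ be the new left endpoints of $I,I'$.
In the basis $(x-t)^k$, the $(I,z)$-cells have sides $2^{z+u_k}$, with $u$ as in
Lemma~\ref{convex}. The positive $u_k$ have sum at most $6q$, because $d\le5$.
So each $(I,z)$-cell meets $O(2^{6q})$ of the $(J_i,z)$-cells, and the conditional
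contribution to $f_{i+q}^*-f_i^*$ is at most $6q+O(1)$.

If $|t-t'|\ge4^{-p}$ we do better. Use the basis $(x-t)^k(x-t')^{d-1-k}$ to
define $g$ for the conditional law of $P$. The change to the basis $(x-t)^k$ is
triangular, it and its inverse have entries at most $2^{O(p)}$ in size, and $u_k$
increases with $k$. Hence the mean over $z$ of the entropy of $P$ given its
$(I,z)$-cell is $g(u)+O(p)$. Likewise we get $g(-u)+O(p)$ for $I'$ and
$g(0)+O(p)$ for $J_i$. The law of $(P,I,I')$ is symmetric in $I$ and $I'$.
So Lemma~\ref{convex} and \eqref{star} give
\[
f_{i+q}-f_i\le6q\pi_i+O(p+q^2/w),
\]
where $\pi_i$ is the probability that $|t-t'|<4^{-p}$.

Suppose this event has probability $\pi$ given a value of $(P,J_i)$. Then some
three intervals of level $i+p$ carry conditional mass at least $\pi$, and so
$J_{i+p}$ has conditional entropy at most $2p(1-\pi)+O(1)$. Averaging, we get
$h_{i+p}-h_i\le2p(1-\pi_i)+O(1)$. Thus
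\[
\frac{f_{i+q}-f_i}q\le6-3\,\frac{h_{i+p}-h_i}p+O(n^{-1/4}).
\]
Summing over $0\le i\le n-q$ gives $f_n\le6n-3h_n+O(n^{3/4})$.
\end{proof}

\begin{prop}
\label{tangency}
Let $(P_y)$ be a finite family in $V$, let $0<\sigma\le1$, and fix $C\ge1$. Put
\begin{align*}
m(y)&=\#\{y':\|P_y-P_{y'}\|_{[0,1]}\le1\},\\
m_t(y)&=\#\{y':\|P_y-P_{y'}\|_{[t,t+\sigma]}\le C\sigma^{(d-1)/2}\}.
\end{align*}
Then, uniformly in the family,
\[
\int_{-C}^C\sum_ym_t(y)^{1/3}\,dt\ll\sigma^{-\eps}\sum_ym(y)^{1/3}.
\]
\end{prop}

\begin{proof}
By \eqref{grid} and translation we may restrict to $0\le t<1$. Choose $n\ge1$
with $4^{-n}\asymp\sigma$. By \eqref{grid} again, it suffices to prove for every
finitely supported measure $\nu\ne0$ on $V$ that
\[
Z:=\sum_J\sum_A\nu(A)^{4/3}\le4^n\,2^{O(n^{3/4})}\sum_{A_0}\nu(A_0)^{4/3}.
\]
Here $J$ has level $n$, $A$ is a $(J,0)$-cell, and $A_0$ is a unit cell.
As $Z$ is convex in $\nu$, we may keep the masses $\nu(A_0)$ fixed and assume that
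each unit cell contains at most one atom.

Give $(P,J)$ the probability $\nu(P)\nu(A)^{1/3}/Z$, where $A=[P]_{J,0}$.
Then $\Ent(P\mid J,A)={\bf E}\log(\nu(A)/\nu(P))$. On writing out $\Ent(P,J)$ we
find that
\[
\log Z=\Ent(J\mid P)+\tfrac13\Ent(P\mid J,A)
+\big(\Ent(P)+\tfrac43{\bf E}\log\nu(P)\big).
\]
The first two terms total at most $2n+O(n^{3/4})$, by Lemma~\ref{entropy}.
The last is at most $\log\sum_P\nu(P)^{4/3}$, by Jensen's inequality.
\end{proof}

\section{Estimating the exponential sum at high frequencies}
\label{High}

Until Proposition~\ref{highbound} we assume $M^{1/4}\le H\le M^{2/5}$, and we put
\[
w=M^{1/3}/H,\quad \ell=M^{1/3}H^{-2/3},\quad n=\ell/w^2,\quad
\rho(L)=M^{-1/6}L^{-1/2}.
\]
Then $1\le\ell\le M^{1/6}$, $\rho(\ell)=w/\ell^2$, and $n\ge\max(1,w^{-3})$.

\subsection{The space of affine lattices}

Let $G$ be the group of matrices
$\left(\begin{smallmatrix}A&b\\0&1\end{smallmatrix}\right)$ with
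$A\in{\rm SL}_2(\R)$ and $b\in\R^2$, acting on row vectors $(r,s,z)$.
Let $\Gamma$ be its group of integer points. The one-parameter subgroup given by
\[
(r,s,z)u(t)=(r,\ s-tr,\ z+2ts-t^2r)
\]
preserves $\Psi(r,s,z)=z+s^2/r$. With $D_L={\rm diag}(1,L^{-1},L^{-2})$ we have
$D_L^{-1}u(t)D_L=u(t/L)$. Let $B_L(C)$ be the set of $g\in G$ such that
\[
|D_L^{-1}gD_L-u(t)|\le C\rho(L)\quad\hbox{for some }|t|\le C.
\]
For fixed $C$ its measure is $\asymp\rho(L)^4L^3=LM^{-2/3}$.

Let $\tau$ run over the points of $M^{-1/2}\Z$ within $M^{-1/2}$ of $\calI_0$.
Put $a_\tau=(M\phi''(\tau)/2)^{1/3}$, and define $g_\tau\in G$ by
\[
(\xi,0)g_\tau=\big(\xi_1/a_\tau,\ a_\tau(\xi_2-\tau\xi_1),\
M\phi(\tau)\xi_1+M\phi'(\tau)(\xi_2-\tau\xi_1)\big).
\]
Thus $\Psi((\xi,0)g_\tau)$ is $M\Phi(\xi)$ with $\phi$ replaced by its quadratic
Taylor polynomial at $\tau$.

Choose $L_0\asymp M^{1/6}$, larger than every $a_\tau^2M^{-1/2}$, with $L_0/\ell$
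a positive power of 2. For $L=L_0,L_0/2,\dots,\ell$, let $Y_L$ be the family of all
\[
\gamma g_\tau u(jL),\qquad\gamma\in\Gamma,\quad j\in\Z,\quad0\le j<L_0/L.
\]
It has $\asymp M^{2/3}/L$ orbits. Let $m_{L,C}(y)$ count the $y'\in Y_L$ with
$y^{-1}y'\in B_L(C)$, and let $\calE(L,C)$ be the mean of $m_{L,C}^{1/3}$ over
$\Gamma\backslash Y_L$.

\subsection{The spacing of the arcs}

\begin{lemma}
\label{start}
For fixed $C$ we have $\calE(L_0,C)\ll1$.
\end{lemma}

\begin{proof}
Put $R=M^{1/4}$, so that $\rho(L_0)\asymp1/R$ and there are $\asymp R^2$ values of
$\tau$. Suppose $g_\tau^{-1}\gamma g_{\tau'}\in B_{L_0}(C)$, where $\gamma$ has
linear part $\left(\begin{smallmatrix}\alpha&\beta\\c&\delta\end{smallmatrix}\right)$.
With $a=a_\tau$ and $a'=a_{\tau'}$, the linear part of the product is
\[
\begin{pmatrix}
(a/a')(\alpha+c\tau)&aa'\big(\beta+\delta\tau-\tau'(\alpha+c\tau)\big)\\
c/(aa')&(a'/a)(\delta-c\tau')
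\end{pmatrix}.
\]
Hence $c\ll R$, the entries $\alpha,\beta,\delta$ are $O(1+|c|)$, and
\[
\alpha+c\tau=\frac{a'}a+O(R^{-1}),\qquad
\tau'=\frac{\beta+\delta\tau}{\alpha+c\tau}+O(R^{-2}).
\]
There are $O(1+|c|)$ linear parts with a given $c$, since
$\alpha\delta-\beta c=1$. The linear part and $\tau$ leave $O(1)$ choices for
$\tau'$.

Take two solutions $(\tau_1,\tau_1')$, $(\tau_2,\tau_2')$ with the same linear
part. As $\alpha+c\tau_i\asymp1$, the second relation gives
$\tau_1'-\tau_2'\ll|\tau_1-\tau_2|+R^{-2}$. The first then gives
$c(\tau_1-\tau_2)\ll|\tau_1-\tau_2|+R^{-1}$. So once $|c|$ exceeds a constant,
each linear part allows $O(R/|c|)$ values of $\tau$. If $k(\tau)$ is the number of
choices of $\tau'$ and the linear part, we conclude that $\sum_\tau k(\tau)\ll R^2$.

Given these choices, the $t$ in the definition of $B_{L_0}(C)$ is determined to
within $O(1/R)$. So two possible translation parts of $\gamma$ differ by a vector
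$v\in\Z^2$ with $a(v_1+\tau v_2)\ll L_0^2/R$ and $v_2/a\ll L_0/R$, that is,
\[
v_1+\tau v_2\ll1/R,\qquad v_2\ll R.
\]
Let $h(\tau)$ count these $v$. For each $v_2\ne0$ there are $O(|v_2|)$ values of
$v_1$, each allowing $O(R/|v_2|)$ values of $\tau$. So $\sum_\tau h(\tau)\ll R^2$.
Finally, $m_{L_0,C}(g_\tau)^{1/3}\le(k(\tau)h(\tau))^{1/2}\le k(\tau)+h(\tau)$.
\end{proof}

\begin{lemma}
\label{step}
For fixed $C$ we have $\calE(\ell,C)\ll M^\eps$.
\end{lemma}

\begin{proof}
We can pass from $L_0$ to $\ell$ in $O(1)$ steps $L\to\sigma L$, with $\sigma$ a
power of 2 in $[M^{-1/30},1]$. By Lemma~\ref{start}, it suffices to show that
$\calE(\sigma L,C)\ll M^\eps\calE(L,C')$ for some $C'$ depending on $C$.
Conjugate everything, including $\Gamma$, by $D_L$. The members of $Y_{\sigma L}$
are then $yu(t)$, with $y\in Y_L$ and $t\in\sigma\Z\cap[0,1)$.
Put $\rho=\rho(L)$ and $\rho_1=\rho\sigma^{-3/2}=o(1)$.
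Since $\rho\le\sigma^5$, we have $\rho_1\le\sigma$ and $\rho_1^2\le\rho\sigma^{3/2}$.

To an element of the Lie algebra of $G$ we attach a cubic:
\[
U=\begin{pmatrix}b_1&b_2&b_4\\b_3&-b_1&b_5\\0&0&0\end{pmatrix},\qquad
P_U(x)=b_4+(2b_2+b_5)x-3b_1x^2-b_3x^3.
\]
This is the derivative of $\Psi((1,x,-x^2)\exp(\theta U))$ at $\theta=0$.
It follows that
\[
P_{u(t)Uu(-t)}(x)=P_U(x-t),\qquad
P_{D_\sigma UD_\sigma^{-1}}(x)=\sigma^2P_U(x/\sigma).
\]
The map $U\mapsto P_U$ has kernel $\R u'(0)$, and it is an isomorphism from the
subspace $\mathfrak h=\{b_2=0\}$ to the cubics. As
$\rho(\sigma L)=\rho\sigma^{-1/2}$, each element of $B_{\sigma L}(C)$ has the form
\begin{equation}
\label{small}
\exp(U)u(t''),\quad t''\ll\sigma,\quad U\ll\rho_1,\quad
\|P_U\|_{[0,2\sigma]}\ll\rho\sigma^{3/2}.
\end{equation}

Let $\calB(K)$ be the set of $\exp(U)u(t)$ with $U\in\mathfrak h$,
$|U|\le K\rho_1$ and $|t|\le K$. For fixed $K$ its measure is $\asymp\rho_1^4$.
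Fix $z\in G$ and a large constant $K$. For $y\in Y_L$ lying in $z\calB(K)$, write
$y=z\exp(U_y)u(t_y)$ in this way, and put $P_y=P_{U_y}/\rho$.
We apply Proposition~\ref{tangency} to this family, with $d=4$.

If $\|P_y-P_{y'}\|_{[0,1]}\le1$, then $U_y-U_{y'}\ll\rho$, and so
$y^{-1}y'\in B_L(C')$. Thus $m(y)\le m_{L,C'}(y)$.

Next let $y\in z\calB(1)$, and suppose that $y'u(t')$ is counted by
$m_{\sigma L,C}(yu(t))$. By \eqref{small},
\[
y^{-1}y'=u(t)\exp(U)u(t''-t').
\]
So $y'\in z\calB(K)$ if $K$ is large enough. Also $y,t,y'$ determine $t'$ to
within $O(\sigma)$, which leaves $O(1)$ choices. With $t_1=t_y+t$ we have
\[
\exp(-U_y)\exp(U_{y'})=\exp\big(u(t_1)Uu(-t_1)\big)u(t_2)
\]
for some bounded $t_2$, which must be $O(\rho_1)$. Comparing linear terms gives
\[
\rho\big(P_{y'}(x)-P_y(x)\big)=P_U(x-t_1)+O(\rho_1^2)\qquad(x\ll1).
\]
Hence $\|P_y-P_{y'}\|_{[t_1,t_1+2\sigma]}\ll\sigma^{3/2}$. With a suitable
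constant in Proposition~\ref{tangency}, this shows that
$m_{\sigma L,C}(yu(t))\ll m_s(y)$ for all $s\in[t_1,t_1+\sigma]$.
The proposition now gives
\[
\sum_{y\in z\calB(1)}\sigma\sum_tm_{\sigma L,C}(yu(t))^{1/3}
\ll M^\eps\sum_{y\in z\calB(K)}m_{L,C'}(y)^{1/3}.
\]
Integrate over $z\in\Gamma\backslash G$ and use \eqref{unfold}.
\end{proof}

\subsection{A fourth moment}

Let $K_C=[1/C,C]\times[-C,C]$. For $g\in G$ and $\xi\in\Z^2$ write
$(r,s,z)=(\xi,0)g$ and $x=(wr,ws/\ell)$. Define the $\Gamma$-invariant function
\[
F_C(g)=\sup_W\Big|\sum_{\xi\ {\rm primitive}}W(x)\,e(z+s^2/r)\Big|,
\]
the supremum being over $W$ supported in $K_C$ with $C^3$ norm at most 1.

\begin{lemma}
\label{fourth}
For fixed $C$ we have $\int_{\Gamma\backslash G}F_C^4\ll n^2M^\eps$.
\end{lemma}

\begin{proof}
For $1\le\lambda\le2$, right translation by
${\rm diag}(\lambda^{-1/3},\lambda^{1/3},1)$ preserves the measure, replaces
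$s^2/r$ by $\lambda s^2/r$, and keeps the supports within $K_{2C}$.
Expand the translated weight in a Fourier series on a square containing $K_{2C}$.
The coefficients are $O((1+|\nu|)^{-3})$, and each character can be absorbed into
$z$ by another right translation. By Minkowski's inequality,
\[
\int_{\Gamma\backslash G}F_C^4\ll\int_{\Gamma\backslash G}
\Big|\sum_{\xi\ {\rm primitive},\ x\in K_{2C}}e(z+\lambda s^2/r)\Big|^4dg .
\]
Integrate over $\lambda$ against a non-negative majorant of $[1,2]$ whose Fourier
transform is supported in $[-1,1]$, and integrate over $b\in\R^2/\Z^2$.
We must then bound the mean, over ${\rm SL}_2(\Z)\backslash{\rm SL}_2(\R)$, of the
number of quadruples of these vectors with
\[
\xi^{(1)}+\xi^{(2)}=\xi^{(3)}+\xi^{(4)},\qquad
\Big|\frac{s_1^2}{r_1}+\frac{s_2^2}{r_2}-\frac{s_3^2}{r_3}-\frac{s_4^2}{r_4}\Big|\le1 .
\]

Unfold so that $\xi^{(1)}=(1,0)$. The rows of $A$ are then $(r,s)$ and
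$\beta(r,s)+(0,1/r)$, with $0\le\beta<1$, and the measure is a multiple of
$dr\,ds\,d\beta$. We have $r\asymp1/w$, and $(r,s)$ covers an area $O(n)$.
Write $\xi^{(3)}=(k,l)$, $\xi^{(4)}=(k',l')$, $p=k+l\beta$ and $p'=k'+l'\beta$.
The size conditions give $l,l'\ll n$, and $p$, $p'$, $p+p'-1$ are all $\asymp1$.
The inequality becomes
\[
\Big|\frac{(l+l')^2}{p+p'-1}-\frac{l^2}p-\frac{l'^2}{p'}\Big|\le r^3\ll n .
\]
On clearing denominators we get
\begin{equation}
\label{linear}
l^2p'+l'^2p-(lk'-l'k)^2\ll n .
\end{equation}

There are $O(n)$ pairs $l,l'$ with $ll'(l+l')=0$, and for each of them and each
$\beta$ there are $O(1)$ pairs $k,k'$. Otherwise the left side of \eqref{linear}
is linear in $\beta$ with slope $ll'(l+l')$. Say $|l|\ge|l'|$. There are $O(|l|)$
values of $k$. Each confines $\beta$ to an interval of length $O(1/|l|)$, and so
leaves $O(1)$ values of $k'$. The mean number of quadruples is therefore
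\[
\ll n\Big(n+\sum_{l,l'}\frac n{|l'(l+l')|}\Big)\ll n^2\log^2(2n).\qedhere
\]
\end{proof}

\subsection{The estimate}

\begin{prop}
\label{highbound}
If $1\le H\le M^{2/5}$, then $S(M,H)\ll M^{1/6+\eps}H^{4/3}$.
\end{prop}

\begin{proof}
Let $S^*$ be the part of $S$ with $\xi$ primitive. Since
$S(M,H)=\sum_{k\ge1}S^*(kM,H/k)$ and $\frac16-\frac43<-1$, it suffices to prove
the bound for $S^*$ and $0<H\le M^{2/5}$. It is trivial for $H\le M^{1/4}$, so we
are in the range considered above.

Apply a smooth partition of unity in $\xi_2/\xi_1$ at the scale $\ell M^{-2/3}$.
Each piece lies in a triangle of area $O(n)$ with a vertex at the origin.
It contains $O(n)$ primitive vectors, since two consecutive ones span a triangle
of area at least $\frac12$. So the pieces at the ends of $\calI$ contribute $O(n)$.

For any other piece, let $\tau_*$ be its central slope. Let $\tau$ be the last
grid point not exceeding $\tau_*$, and put $y=g_\tau u(j\ell)\in Y_\ell$ with
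$j=\lfloor a_\tau^2(\tau_*-\tau)/\ell\rfloor$. Each $y$ arises $O(1)$ times.
On the piece, the coordinates $x$ attached to $y$ lie in a fixed $K_C$.
By Taylor's theorem, $M\Phi(\xi)-\Psi((\xi,0)y)$ has $C^3$ norm
$O(HM^{-1/2})=O(1)$ as a function of $x$. So the piece is $O(F_C(y))$.

Now let $y=y_1g$ with $g\in B_\ell(1)$, and put $\tilde g=D_\ell^{-1}gD_\ell$ and
$v=w(\xi,0)y_1D_\ell$. Then
\[
\Psi((\xi,0)y)-\Psi((\xi,0)y_1)=\rho(\ell)^{-1}\big(\Psi(v\tilde g)-\Psi(v)\big).
\]
The right side depends only on $(v_1,v_2)$. Since $\tilde g=u(t)+O(\rho(\ell))$ and
$u(t)$ preserves $\Psi$, it has bounded $C^3$ norm on any fixed $K_{C'}$.
Hence $F_C(y)\ll F_{C'}(y_1)$ for some fixed $C'$. Also $B_\ell(1)^{-1}B_\ell(1)$
lies in a fixed $B_\ell(C'')$. So \eqref{holder} and Lemmas~\ref{step} and
\ref{fourth} give
\[
S^*(M,H)\ll n+M^\eps\Big(\frac{M^{2/3}}\ell\Big)^{3/4}
\Big(\frac{M^{2/3}n^2}\ell\Big)^{1/4}\ll M^{2/3+\eps}\,\frac{n^{1/2}}\ell .
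\]
The last expression is $M^{1/6+\eps}H^{4/3}$.
\end{proof}

\section{Estimating the exponential sum at low frequencies}
\label{Low}

Until Proposition~\ref{lowbound} we assume $H^{7/2}\le M\le H^{13/3}$, and we put
\[
\lambda=M/H^5\in[H^{-3/2},H^{-2/3}],\qquad n=(\lambda^3H^2)^{-1/15}\in[1,H^{1/6}].
\]

\subsection{The choice of coordinates}

Let $x=(x_1,x_1\tau)$ with $x_1>0$ and $\tau\in\calI_0$. Let $v=x+(0,\theta)$ with
$\theta\ne0$ small, and write $\Phi_k=\partial_v^k\Phi$. Apart from a linear
function of $t$, we have
\[
\Phi(x+tv)=c\,\theta^2\frac{t^2}{1+t}+O(\theta^3),\qquad c=\frac{\phi''(\tau)}{2x_1},
\]
and this may be differentiated in $t$. So
$\Phi_k(x)=(-1)^kk!\,c\theta^2+O(\theta^3)$ for $2\le k\le7$. By Euler's identity,
the Jacobian of $(\Phi_k,\Phi_{k+1})$ at $x$, in the basis $v,x$, is
\[
(k-1)\Phi_k\Phi_{k+2}-k\Phi_{k+1}^2=-2\,k!\,(k+1)!\,c^2\theta^4+O(\theta^5).
\]
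We may choose $\theta$ so that this is non-zero for $k=4,5$ and $v$ has rational
slope.

After a finite partition of unity and a change of basis in $\Z^2$, we may
therefore assume the following. The weight $W$ is supported in a fixed compact
subset of a small open convex set $\mathcal U$, the function $\Phi$ is smooth on
$\overline{\mathcal U}$, and $(\partial_1^k\Phi,\partial_1^{k+1}\Phi)$ is
bi-Lipschitz on $\mathcal U$ for $k=4,5$. The condition involving $\calI$ still
restricts $\xi$ to a convex set.

Put $\alpha_k(\xi)=M\partial_1^k\Phi(\xi)/k!$ and
$\Delta_k=\alpha_k(\xi')-\alpha_k(\xi)$. For $\xi,\xi'\in H\mathcal U$ and $k\le7$,
homogeneity gives $\alpha_k\ll\lambda H^{6-k}$ and
\begin{equation}
\label{bilip}
\begin{gathered}
\Delta_k\ll\lambda H^{5-k}|\xi-\xi'|,\\
\lambda|\xi-\xi'|\asymp|\Delta_4|/H+|\Delta_5|\asymp|\Delta_5|+H|\Delta_6|.
\end{gathered}
\end{equation}

\subsection{The spacing of the Taylor coefficients}

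For $L\ge1$ put
\[
\delta_k=\min(\beta L^{-k},1)\ \ (1\le k\le4),\quad
\delta_5=\beta L^{-5},\quad\delta_6=\min(\beta L^{-6},\lambda),
\]
where $\beta=\beta(L)$ is determined by $\delta_1\cdots\delta_6=\lambda^4H^2$.
The indices with $\delta_k=\beta L^{-k}$ form an interval $[a,b]$ with $b=5$ or 6.
It has at most five elements, since otherwise
$\lambda^4H^2=(\delta_1\delta_6)^3\le\lambda^3$, whereas $\lambda H^2>1$.
The function $\log\beta$ is piecewise linear in $\log L$. It has $O(1)$ pieces,
inside each of which $[a,b]$ is constant and the slope is $(a+b)/2$.

We need two values of $L$. At $L=n$ we have $\beta=1$, $\delta_k=n^{-k}$ for
$k\le5$, and $\delta_6=\lambda\le n^{-6}$. Define $L_0$ by
$L_0^{-3}=\lambda^2H\max(1,\lambda H)$. At $L=L_0$ we have $\beta=L_0^3$ and
\[
(\delta_1,\dots,\delta_6)=\big(1,1,1,L_0^{-1},L_0^{-2},\min(\lambda^2H,\lambda)\big).
\]
Note that $n\le L_0\le H^{2/3}$.

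Call $\xi,\xi'$ \emph{$L$-close} if $\|\Delta_k\|\le\delta_k$ for $k\le4$ and
$|\Delta_k|\le\delta_k$ for $k=5,6$. For $\Omega\subset\Z^2\cap H\mathcal U$, let
\[
\calE(L,\Omega)=\sum_{\xi\in\Omega}
\#\{\xi'\in\Omega:\xi,\xi'\hbox{ are $L$-close}\}^{1/3}.
\]
By \eqref{grid}, dropping the conditions with $k\notin[a,b]$ changes this by a
bounded factor.

\begin{lemma}
\label{start2}
We have $\calE(L_0,\Omega)\ll H^2(\lambda^2H^3)^{1/3}$.
\end{lemma}

\begin{proof}
Write $L=L_0$. We first show that the number of pairs with $|\Delta_4|\le L^{-1}$
and $|\Delta_5|\le L^{-2}$ is $O(H/(\lambda^2L^3))$. By \eqref{bilip}, the
difference $h=\xi'-\xi$ is $O(1/(\lambda L^2))$. For a large constant $C$, the
pairs with $|h|\le C/(\lambda HL)$ number $O(H^2+\lambda^{-2}L^{-2})$, which is
acceptable.

Fix a larger $h$, fix $\xi_2$, and regard $\Delta_4$ as a function of $\xi_1$.
By \eqref{bilip}, its derivative $5\Delta_5$ has size $\asymp\lambda|h|$ wherever
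$|\Delta_4|\le L^{-1}$, and its second derivative is $O(\lambda|h|/H)$.
So the admissible $\xi_1$ lie in $O(1)$ intervals of length
$O(1/(\lambda|h|L))$, and $1/(\lambda|h|L)\gg1$.
Summing over $\xi_2$ and $h$ proves the claim.

Now cut $\R/\Z\times\R^2$ into boxes $A$ with sides comparable to, and at most,
$\delta_4,\delta_5,\delta_6$. Let $N(A)$ count the $\xi\in\Omega$ with
$(\alpha_4,\alpha_5,\alpha_6)\in A$. By \eqref{bilip}, the real numbers
$\alpha_4(\xi)$ belonging to one box vary by
$O(H\delta_5+H^2\delta_6)=O(H^2\delta_6)$, and $H^2\delta_6\ge1$.
So they occupy $O(H^2\delta_6)$ of the lifts of $A$ to $\R^3$.
By Cauchy's inequality and the claim,
\[
\sum_AN(A)^2\ll H^2\delta_6\cdot\frac H{\lambda^2L^3}=\lambda^2H^5.
\]
As $\sum N(A)\ll H^2$, the lemma follows from H\"older's inequality and
\eqref{grid}.
\end{proof}

\begin{lemma}
\label{step2}
Let $\Omega_0$ be the set of $\xi\in\Z^2$ with $W(\xi/H)\ne0$. Then
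$\calE(n,\Omega_0)\ll H^{2+\eps}(\lambda^2H^3)^{1/3}$.
\end{lemma}

\begin{proof}
Fix a large integer $N$, and pass from $L_0$ to $n$ in $N$ steps $L\to\sigma L$,
where $\sigma=(n/L_0)^{1/N}\ge H^{-1/N}$. Call a step \emph{good} if it lies inside
one linear piece of $\log\beta$ and if, in case $b=5$, we have
$\lambda\le\sigma^2\beta L^{-6}$. Each step multiplies $\beta L^{-6}$ by at least
$\sigma^{-1/2}$. So the number of steps that are not good is bounded independently
of $N$. By \eqref{grid}, each of them multiplies $\calE$ by $O(H^{O(1/N)})$.

For a good step we show that
\begin{equation}
\label{good}
\calE(\sigma L,\Omega)\ll H^\eps\calE(L,\Omega'),\qquad
\Omega'=\Omega-\{0,1,\dots,\lfloor L\rfloor\}e_1,
\end{equation}
where $e_1=(1,0)$. For large $H$, all of the sets and segments that arise stay in
$H\mathcal U$, because $NL_0=o(H)$. So \eqref{good} and Lemma~\ref{start2} will
complete the proof.

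Let $d=b-a+1\le5$. Consider the pairs $y=(\xi,Q)$ with $\xi\in\Omega'$ and
$Q=\sum_{a\le k\le4}q_kx^k\in\Z[x]$. Put
\[
f_y(x)=\beta^{-1}\frac{d^a}{dx^a}\big(M\Phi(\xi+Lxe_1)+Q(Lx)\big),
\]
and let $P_y$ be its Taylor polynomial of degree $d-1$ at 0.
If $\|P_y-P_{y'}\|_{[0,1]}\le1$, then the conditions of $L$-closeness with
$a\le k\le b$ hold up to constants. Also $y$ and $\xi'$ then leave $O(1)$ choices
for $Q'$.

Next let $0\le t\le1$ and $j=\lfloor tL\rfloor$, and suppose that $\xi+je_1$ and
$\xi'+je_1$ are $\sigma L$-close. Integer translation preserves $\Z[x]$, and
$\beta(\sigma L)=\beta\sigma^{(a+b)/2}$. So for every $Q$ there is a $Q'$ such that
$f=f_y-f_{y'}$ satisfies
\[
f^{(i)}(j/L)\ll\sigma^{(d-1)/2-i}\qquad(0\le i<d).
\]
Moreover $f^{(d)}\ll\sigma^2$ on $[0,1]$. If $b=5$, this holds because
$f^{(d)}\ll\lambda L^6/\beta$. If $b=6$, then \eqref{bilip} gives
$\lambda|\xi-\xi'|\ll H\beta L^{-6}\sigma^{-2}$, and hence
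\[
f^{(d)}\ll\beta^{-1}L^7\lambda H^{-2}|\xi-\xi'|\ll\sigma^{-2}L/H\le\sigma^2
\]
for $N\ge12$. Therefore the displayed bounds for $f^{(i)}(j/L)$ hold also for
$P_y-P_{y'}$. Since $0\le t-j/L\le\sigma$, we get
$\|P_y-P_{y'}\|_{[t,t+\sigma]}\ll\sigma^{(d-1)/2}$.

Apply Proposition~\ref{tangency} to the $y$ with all $|q_k|\le K$, divide by the
number of these $Q$, and let $K\to\infty$. This gives
\[
\int_0^1\calE(\sigma L,\Omega'+\lfloor tL\rfloor e_1)\,dt\ll H^\eps\calE(L,\Omega').
\]
Each of the sets on the left contains $\Omega$, which proves \eqref{good}.
\end{proof}

\subsection{The estimate}

\begin{prop}
\label{lowbound}
If $1\le H\le M^{2/7}$, then $S(M,H)\ll M^{1/10+\eps}H^{47/30}$.
\end{prop}

\begin{proof}
The bound is trivial if $M\ge H^{13/3}$, so we are in the range considered above.
The coefficients of $S$ have bounded variation on each line.
Averaging over shifts gives
\[
S(M,H)\ll\frac1n\sum_{\xi\in\Omega_0}\Big|\sum_{1\le j\le n}e(M\Phi(\xi+je_1))\Big|+nH.
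\]
Since $\lambda n^6\le1$, partial summation shows that the inner sum is $O(F(z))$
whenever $|z_k-\alpha_k(\xi)|\le n^{-k}$ for $1\le k\le5$, where
\[
F(z)=\max_{J\le n}\Big|\sum_{1\le j\le J}e(z_1j+\dots+z_5j^5)\Big|.
\]
The equations $j_1+j_2=j_3+j_4$ and $j_1^2+j_2^2=j_3^2+j_4^2$ have only the
trivial solutions. So, on completing the sum, we have
$\int_0^1\int_0^1F^4\,dz_1dz_2\ll n^2\log^4(2n)$, uniformly in $z_3,z_4,z_5$.
Only $z_5\ll\lambda H$ is relevant, because $n^{-5}\le\lambda H$.

Apply \eqref{holder} with $G=\R^5$, $\Gamma=\Z^4\times\{0\}$ and
$B=\prod_k[-n^{-k},n^{-k}]$. By Lemma~\ref{step2}, the sum over $\xi$ is
\[
\ll H^\eps\big(H^2(\lambda^2H^3)^{1/3}\big)^{3/4}
\big(n^{15}\cdot\lambda H\cdot n^2\big)^{1/4}=H^{2+\eps}n^{1/2}.
\]
Thus $S(M,H)\ll H^{2+\eps}n^{-1/2}$, and $n^{-1/2}=M^{1/10}H^{-13/30}$.
\end{proof}

\section{Counting lattice points}
\label{Lattice}

Let $\calD\subset\R^2$ be a compact region bounded by a simple closed curve.
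Suppose the curve consists of finitely many $C^\infty$ arcs whose curvature does
not vanish, even at the endpoints. We do not assume that $\calD$ is convex.
We recall the standard passage from $\calD$ to the sums $S(M,H)$.

Take a smooth partition of unity on $\calD$. On the support of each part, choose
a basis of $\Z^2$ in which no tangent to the boundary is vertical. Apply Euler's
summation formula first vertically and then horizontally. The vertical integrals
form a continuous function whose derivative has bounded variation, so the second
step has error $O(1)$. Hence $\#(M\calD\cap\Z^2)-|\calD|M^2$ is, up to $O(1)$, a
sum of $O(1)$ smoothly weighted sums of the form
\[
\Sigma(M)=\sum_{m\in MI}\psi(Mf(m/M)).
\]
Here $I$ is an interval and $\pm f$ has a boundary arc as its graph.
Partial summation replaces the smooth factor by an integral over $I$ against a
fixed finite measure.

Fix a non-negative $\eta\in C_c^\infty(0,1)$ of integral 1, and let
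$M^{-1}\le\delta\le1$. Since $\psi(x+s)\le\psi(x)+s$ for $s\ge0$,
\[
\int\psi(x+\delta s)\eta(s)\,ds-\delta\le\psi(x)\le
\int\psi(x-\delta s)\eta(s)\,ds+\delta .
\]
The two integrals have Fourier coefficients $-\hat\eta(\mp\delta h)/(2\pi ih)$ for
$h\ne0$, and these are negligible for $|h|>M^\eps/\delta$.
By conjugation it is enough to treat $h>0$ and $f''<0$.
Put $\phi(f'(x))=f(x)-xf'(x)$, so that $\phi''=-1/f''>0$.
Van der Corput's transformation \cite[Lemma 3.6]{GK} states that
\begin{multline*}
\sum_{m\in MI}e(hMf(m/M))=\Big(\frac Mh\Big)^{1/2}
\sum_{k/h\in f'(I)}\phi''(k/h)^{1/2}\,e\big(M\Phi(h,k)-\tfrac18\big)\\
+O\big((M/h)^{1/2}+\log(2h)\big).
\end{multline*}
After a smooth dyadic partition in $h$ we obtain
\begin{equation}
\label{reduce}
\Sigma(M)\ll\delta M+M^{1/2}+M^{1/2}\sum_{\pm}\sum_HH^{-3/2}|S_\pm(M,H)|.
\end{equation}
Here $H\ll M^\eps/\delta$ runs over powers of 2, and the $S_\pm$ are sums of the
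type $S$. Their weights depend on $\delta$ and $H$, but not otherwise on $M$.

\begin{theorem}
\label{latticetheorem}
For $\calD$ as above and $M\ge1$,
\[
\#(M\calD\cap\Z^2)=|\calD|M^2+O(M^{13/21+\eps}).
\]
\end{theorem}

\begin{proof}
Take $\delta=M^{-8/21}$ in \eqref{reduce}, and note that $8/21<2/5$.
By Proposition~\ref{lowbound}, a term with $H\le M^{2/7}$ contributes
$O(M^{3/5+\eps}H^{1/15})$. By Proposition~\ref{highbound}, a term with
$H\ge M^{2/7}$ contributes $O(M^{2/3+\eps}H^{-1/6})$.
Both bounds are $O(M^{13/21+\eps})$.
\end{proof}

\section{Counting elliptic curves with a Galois-stable cyclic subgroup of order 4}

\subsection{The main theorem}
\label{Main}

For $x=(a,b)\in\R^2$ put
\[
h(x)=\max\big\{4|a^2-3b^2|^3,\ 27b^2(a^2-2b^2)^2\big\}^{1/6},\qquad
\calR=\{x:h(x)\le1\}.
\]
The two forms have no common real factor, so $\calR$ is compact.
Its boundary consists of finitely many arcs of level curves of products
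$F=\prod L_i$ of two or three pairwise independent real linear forms.
If $x(s)$ is a regular parametrization of such an arc, then differentiating
$\log|F|$ twice gives
\[
\nabla\log|F|\cdot x''=\sum_i\big(L_i(x')/L_i(x)\big)^2>0 .
\]
Also $\nabla\log|F|\cdot x=\deg F>0$. So every arc has non-zero curvature and
bends away from the origin, and no tangent line passes through the origin.

Let $T=X^{1/6}$ and define
\begin{align*}
\Delta(t)&=\#\{x\in\Z^2:0<h(x)\le t\}-|\calR|t^2,\qquad
E_0(T)=\sum_{d\ge1}\mu(d)\Delta(T/d^2),\\
E(T)&=N_1(T^6)-c_{1,1}T^2-c_{1,2}T.
\end{align*}
Note that $\Delta(t)=-|\calR|t^2$ for small $t$.

By \cite[Proposition 4.1]{PS}, $N_1(X)+N_2(X)$ is the number of
$(a,b)\in T\calR\cap\Z^2$ with $a>0$, $a\ne3|b|/2$ and $\gcd(a,b)$ squarefree.
Let $Q(y)$ count the squarefree integers in $[1,y]$, and put
$\kappa=2^{-1/3}3^{-1/2}$. As in \cite[\S4]{PS}, the line $a=0$ carries
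$2Q(\kappa T)$ points with squarefree gcd, and so does the locus $a=3|b|/2$.
By symmetry and M\"obius inversion,
\[
N_1(X)=\frac{|\calR|}{2\zeta(4)}T^2+\frac12E_0(T)-3Q(\kappa T)-N_2(X).
\]
We have $Q(y)=y/\zeta(2)+o(y^{1/2})$ and $N_2(X)=c_{2,1}T+o(T^{1/2})$, by
\cite[Proposition 5.9 and Theorem 5.11]{PS}. Since
$c_{1,1}=|\calR|/(2\zeta(4))$ and $c_{1,2}=-3\kappa/\zeta(2)-c_{2,1}$, it follows that
\begin{equation}
\label{EE0}
E(T)=\tfrac12E_0(T)+o(T^{1/2}).
\end{equation}

\begin{theorem}
\label{maintheorem}
For every $\eps>0$ and $X\ge1$,
\[
N_1(X)=c_{1,1}X^{1/3}+c_{1,2}X^{1/6}+O(X^{13/126+\eps}).
\]
\end{theorem}

\begin{proof}
Theorem~\ref{latticetheorem} gives $\Delta(t)\ll t^{13/21+\eps}$ for all $t>0$.
As $\sum d^{-26/21}$ converges, $E_0(T)\ll T^{13/21+\eps}$. Now use \eqref{EE0}.
\end{proof}

\subsection{The error term in mean square}
\label{Mean}

\begin{theorem}
\label{meantheorem}
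For every $\eps>0$ and all large $X$, with $T=X^{1/6}$,
\[
X^{1/12}\ll\frac1T\int_T^{2T}|E(t)|\,dt\le
\Big(\frac1T\int_T^{2T}E(t)^2\,dt\Big)^{1/2}\ll X^{1/12+\eps}.
\]
In particular, the error in Theorem~\ref{maintheorem} is not $o(X^{1/12})$.
\end{theorem}

\begin{proof}
By \eqref{EE0} we may replace $E$ by $E_0$. For the upper bound, take $U\ge1$ and
use \eqref{reduce} for $U\le M\le2U$, with $\delta=U^{-1/2}$.
No tangent to $\partial\calR$ passes through the origin, so $\phi$ does not vanish.
Hence only $O(H^3)$ pairs of terms of $S$ have $|\Phi(\xi)-\Phi(\xi')|\le1$.
Integrating against a majorant of $[U,2U]$ with Fourier transform supported in
$[-1/U,1/U]$, we get $\int_U^{2U}|S(M,H)|^2dM\ll UH^3$.
So the root mean square of $\Delta$ on $[U,2U]$ is $O(U^{1/2+\eps})$.
This is trivial for $U<1$. Minkowski's inequality over $d$ gives the upper bound.

For the lower bound, fix a non-negative $\omega\in C_c^\infty(1,2)$, not
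identically zero. For $\lambda\ge1$ put
\[
V(\lambda,t)=\sum_{x\in\Z^2}\omega(h(x)/t)\,e(\lambda h(x)).
\]
The plane is a union of finitely many closed sectors on each of which $h$ is
smooth, with $\partial_a^2h$ or $\partial_b^2h$ of size $\asymp1/|x|$.
The second derivative test \cite[Theorem 2.2]{GK}, applied on lines, gives
\begin{equation}
\label{Vbound}
V(\lambda,t)\ll\lambda^{1/2}t^{3/2}\qquad(\lambda\ge1,\ t>0).
\end{equation}

Now fix $\lambda$. On each line the phase has bounded, piecewise monotone
derivative. Apply the truncated Poisson formula \cite[Lemma 3.5]{GK} in each
variable, and then write $x=tuy$ with $y\in\partial\calR$.
With $\omega_1(u)=u\omega(u)$, we get
\[
V(\lambda,t)=t^2\sum_{|\xi_1|,|\xi_2|\le C_\lambda}\int_{\partial\calR}
\hat\omega_1\big(t(\xi\cdot y-\lambda)\big)\,|\det(y,dy)|+O_\lambda(t),
\]
where $C_\lambda$ is any sufficiently large constant.
A transversal intersection of an arc with the line $\xi\cdot y=\lambda$
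contributes $O(t)$. At a tangency we have $\xi\cdot y-\lambda\sim cs^2$ in the arc
length $s$, and $c>0$ because the arc bends away from the origin.
So each tangency contributes asymptotically a positive multiple of
\[
t^{3/2}\int_0^\infty\hat\omega_1(s^2)\,ds
=t^{3/2}\,\frac{e(-1/8)}{2\sqrt2}\int u^{1/2}\omega(u)\,du\ne0 .
\]
Therefore $A(\lambda)=\lim_{t\to\infty}t^{-3/2}V(\lambda,t)$ exists.
Choosing a boundary point with a rational tangent direction, we find a
$\lambda_0\ge1$ with $A(\lambda_0)\ne0$.

By \eqref{Vbound} we have $A(\lambda)\ll\lambda^{1/2}$.
Put $B(\lambda)=\sum_d\mu(d)d^{-3}A(\lambda d^2)$. Then
$A(\lambda_0)=\sum_kk^{-3}B(\lambda_0k^2)$, the double sum being absolutely
convergent. So we can fix $\lambda\ge1$ with $B(\lambda)\ne0$.
By \eqref{Vbound} and dominated convergence,
\[
\int\omega(t/T)e(\lambda t)\,dE_0(t)=\sum_d\mu(d)V(\lambda d^2,T/d^2)+O(1)
=(B(\lambda)+o(1))T^{3/2}.
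\]
Integration by parts shows that the left side is $O(\int_T^{2T}|E_0(t)|\,dt)$.
This completes the proof.
\end{proof}

\end{document}
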